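\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,thmtools}
\usepackage[T1]{fontenc}
\usepackage[margin=1.25in]{geometry}
\usepackage[parfill]{parskip}
\usepackage[hidelinks]{hyperref}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\tG}{\widetilde{G}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{On the maximum number of cycles in a graph\\ with given cyclomatic number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $\psi(r)$ be the maximum number of cycles in a connected graph with cyclomatic number $r$. In 1981, Entringer and Slater conjectured that $\psi(r)=(1+o(1))2^{r-1}$. Aldred and Thomassen confirmed this for planar graphs and showed that $\psi(r)\leq \frac{15}{16}2^r$ in general. We prove the conjecture. In fact, for all sufficiently large $r$ we determine $\psi(r)$ exactly, and we show that the extremal graph is unique up to subdividing edges and attaching trees.

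We also prove a strong form of stability. For some absolute constant $\gamma>0$, every large connected loopless cubic graph with at least $(1/2-\gamma)2^r$ cycles is a cyclic chain of pieces with two or four vertices each.
\end{abstract}

\section{Introduction}

How many cycles can a graph have? One of the oldest answers is in terms of the \emph{cyclomatic number}, which for a connected graph $G$ is $r=e(G)-v(G)+1$. This is the dimension of the cycle space of $G$, that is, of the binary vector space of edge sets in which all degrees are even. Every cycle is a non-zero element of this space, so $G$ has at most $2^r-1$ cycles, a bound which goes back to Ahrens \cite{Ahr} in 1897. Mateti and Deo \cite{MD} showed that it is attained by essentially only four graphs, the largest being $K_{3,3}$.

Write $\psi(r)$ for the maximum number of cycles in a connected graph with cyclomatic number $r$. In 1981, Entringer and Slater \cite{ES} proved that the maximum is attained by a cubic graph, observed that the M\"obius ladder gives $\psi(r)\geq 2^{r-1}+r^2-3r+3$, and conjectured that $\psi(r)=(1+o(1))2^{r-1}$. In other words, at most about half of the elements of a large cycle space should be cycles. Aldred and Thomassen \cite{AT} proved the conjecture for planar graphs. For general graphs they obtained $\psi(r)\leq \frac{15}{16}2^r$, which to our knowledge has remained the best upper bound. The lower bound was improved by Horak and Kim \cite{HK}, and the same question for Hamiltonian graphs was studied by Shi \cite{Shi} and by Rautenbach and Stella \cite{RS}.

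Our main result settles the conjecture and, for large $r$, gives the exact answer. We first describe the graphs involved.

\begin{definition}
A \emph{bead} is one of the following three graphs, each equipped with two \emph{left} and two \emph{right} half-edges.
\begin{itemize}
\item A \emph{square} is a $4$-cycle with left half-edges at two opposite vertices and right half-edges at the other two.
\item A \emph{rung} is an edge with one left and one right half-edge at each end.
\item A \emph{bar} is an edge with both left half-edges at one end and both right half-edges at the other.
\end{itemize}
A \emph{necklace} is a cubic graph obtained from a cyclic sequence of at least three beads by joining the right half-edges of each bead to the left half-edges of the next, in either of the two ways. We call the two edges between consecutive beads a \emph{junction}. For $r\geq 6$, let $N_r$ be the necklace consisting of $\lfloor (r-1)/2\rfloor$ squares and, if $r$ is even, one rung.
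\end{definition}

The graph $N_r$ has cyclomatic number $r$. It does not depend on how the half-edges are joined, since a square has an automorphism swapping only its two right vertices.\footnote{For odd $r$ these graphs are known as crossed prisms. Our contribution is the upper bound, not the construction.}

\begin{restatable}{theorem}{mainthm}\label{thm:main}
There exists $r_0$ such that for all $r\geq r_0$, writing $x=\lfloor (r-1)/2\rfloor$, we have
\[
\psi(r)=2^{r-1}+\begin{cases}(4x+1)2^{x-1}-3x&\text{if $r$ is odd,}\\ (4x+9)2^{x-1}-3x-4&\text{if $r$ is even.}\end{cases}
\]
The extremal graphs are those obtained from $N_r$ by subdividing edges and attaching trees. In particular, $\psi(r)=2^{r-1}+\Theta(r2^{r/2})$.
\end{restatable}

We deduce this from a description of all large cubic graphs which come close to the conjectured bound.

\begin{restatable}{theorem}{stabthm}\label{thm:stab}
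There exist $\gamma>0$ and $r_0$ such that if $G$ is a connected loopless cubic graph with cyclomatic number $r\geq r_0$ and with at least $(1/2-\gamma)2^r$ cycles, then $G$ is a necklace.
\end{restatable}

Conversely, we will see that every necklace has more than $2^{r-1}$ cycles.

Our approach has some resemblance to the one used by Beke and Janzer \cite{BJ} to determine the maximum number of $k$-cycles in a large $C_{k-2}$-free graph for odd $k\geq 7$. Building on Kr\'al', Norin and Volec \cite{KNV} and on Grzesik and Kielak \cite{GK}, they weight each cycle by the probability that a random process traces it out step by step. They use these weights to force an approximate cyclic structure on a near-extremal graph, and then make that structure exact. We follow them in passing from stability to an exact result, while our weights come from the components of a random even subgraph (see \cite{GJ} for this model). The weights are used to show that, unless the graph has a cyclic structure, a random even subgraph is likely to have several short components.

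We prove both theorems in Section \ref{sec:proofs}. Section \ref{sec:remarks} contains consequences for Hamiltonian graphs, planar graphs and graphs of large girth.

\section{The proof of Theorem \ref{thm:main} and Theorem \ref{thm:stab}}\label{sec:proofs}

\subsection{The proof of Theorem \ref{thm:stab}}

The argument runs as follows. In Lemma \ref{lem:weights} we compute the weights of cycles and of pairs of cycles. In Lemma \ref{lem:thin}, which is the main step, we use them to show that if a positive proportion of the cycle space consists of cycles, then every vertex set with small boundary contains a cycle of bounded length. In Lemma \ref{lem:parity} and Lemma \ref{lem:ring} we deduce that if the proportion is nearly $1/2$, then the graph is a cyclic chain of bounded pieces. Finally, Lemma \ref{lem:lines} allows us to identify these pieces.

\textbf{Notation.} Graphs may have loops and parallel edges, which form cycles of length one and two. The length of a path or cycle $H$ is denoted by $|H|$, and its \emph{weight} is $w(H)=2^{-|H|}$. For a vertex set $S$, we write $\partial(S)$ for the number of edges with exactly one end in $S$. The graph $G-D$ is obtained by deleting the vertices of $D$, and $\cC(G)$ is the cycle space of $G$. Disjoint means vertex-disjoint. All logarithms are binary.

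Throughout this subsection, $G$ is a connected loopless cubic graph with cyclomatic number $r$, so it has $2r-2$ vertices. Let $Z$ be a uniformly random element of $\cC(G)$. Then $G$ has exactly $2^r\,\PP(Z\text{ is a cycle})$ cycles. As $G$ is cubic, $Z$ is a union of disjoint cycles, which we call its components.

For a cycle $D$, let $E_D$ be the event that $D$ is a component of $Z$, and let $p(D)=\PP(E_D)$. If we trace a component of $Z$ edge by edge, then each step is either forced or a fair choice between two edges. So $w(D)$ is the value that $p(D)$ takes when no step along $D$ is forced.

A \emph{link} between disjoint cycles $D$ and $D'$ is either an edge joining them or a component of $G-D-D'$ adjacent to both. Let $\lambda(D,D')\geq 1$ be the number of links.

\begin{lemma}\label{lem:weights}
Every cycle $D$ satisfies $p(D)\geq w(D)$, with equality if $D$ has no chord and $G-D$ is connected. If $D$ and $D'$ are disjoint cycles, then
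\[
\PP(E_D\cap E_{D'})=2^{\lambda(D,D')-1}p(D)p(D').
\]
\end{lemma}

\begin{proof}
If a vertex set $Y$ is incident with $e$ edges and $G-Y$ has $\kappa$ components, then
\begin{equation}\label{eqn:dim}
\dim\cC(G-Y)-r=|Y|-e+\kappa-1.
\end{equation}
The event $E_D$ is the coset $D+\cC(G-D)$. If $D$ has $h$ chords, then it is incident with $2|D|-h$ edges, so $p(D)=2^{h+\kappa-1}w(D)$. Since $h+\kappa\geq 1$, the first assertion follows.

Similarly, $E_D\cap E_{D'}$ is a coset of $\cC(G-D-D')$. Suppose that $G-D-D'$ has $a$ components adjacent only to $D$, $a'$ adjacent only to $D'$, and $b$ adjacent to both, and that $g$ edges join $D$ to $D'$. Then $G-D$ has $a+1$ components and $G-D'$ has $a'+1$. Applying (\ref{eqn:dim}) three times gives $\PP(E_D\cap E_{D'})=2^{g+b-1}p(D)p(D')$.
\end{proof}

Call a non-empty vertex set $S$ \emph{thin} if $\partial(S)\leq |S|^{1/2}$.

\begin{lemma}\label{lem:thin}
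For every $\epsilon>0$ there exists $C$ such that if $G$ has at least $\epsilon 2^r$ cycles, then every thin set contains a cycle of length at most $C$.
\end{lemma}

\begin{proof}
If $G[S]$ is a forest, then $\partial(S)\geq |S|+2$, so every thin set contains a cycle. It is therefore enough to bound the size of the inclusion-minimal thin sets. Let $S$ be such a set and let $N=|S|$. We will show that $\PP(Z\text{ is a cycle})=o(1)$, where all asymptotics are as $N\to\infty$, uniformly in $G$. Set
\[
L=\lfloor(\log N)^3\rfloor,\qquad m=100L^2,\qquad \rho=\lfloor 3\log L\rfloor,\qquad R=\lceil 12\log L\rceil.
\]
Note that $L$, $m$ and $2^R$ are all $N^{o(1)}$.

Suppose that $S$ is partitioned into sets $S_1,S_2$ of sizes $1\leq a\leq b$ with at most $\sqrt a/4$ edges between them. Then $\partial(S_1)+\partial(S_2)\leq\sqrt{a+b}+\sqrt a/2\leq \sqrt a+\sqrt b$, so one of them is thin, contrary to minimality. Hence $G[S]$ is connected, and any partition of $S$ into two sets of size at least $m$ has more than $2L$ edges between the parts.

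For each vertex of $S$ with a neighbour outside $S$, choose a connected $m$-vertex subset of $S$ containing it. Let $U$ be obtained from $S$ by removing all these subsets, so $|S\setminus U|\leq m\sqrt N$. Call a cycle \emph{admissible} if it lies in $U$ and has length at most $L$. Call a component \emph{small} if it has fewer than $m$ vertices, and call a link small if it is an edge or a small component.

\begin{claim}\label{claim:giant}
If $D$ and $D'$ are admissible (and possibly equal), then all but at most one of the components of $G-D-D'$ are small.
\end{claim}

\begin{proof}
Let $T$ be a component which is not small. It contains a neighbour of $D\cup D'$, so it meets $S$. Hence either $T\subset S$, or $T$ contains an edge leaving $S$ and therefore one of the chosen $m$-vertex subsets. In both cases $T$ contains a component of $G[S]-D-D'$ with at least $m$ vertices. Such a component sends at most $2L$ edges to the rest of $S$, so there cannot be two of them.
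\end{proof}

For a family $\cF$ of admissible cycles, let $X$ be the number of components of $Z$ in $\cF$, and let $\mu=\mathbb{E}X=\sum_{D\in\cF}p(D)$. Let $\Delta$ be the sum of $\PP(E_D\cap E_{D'})$ over the ordered pairs of disjoint cycles in $\cF$ which have a small link. Every other disjoint pair has $\lambda(D,D')=1$ by Claim~\ref{claim:giant}, and distinct intersecting cycles are never both components. So Lemma \ref{lem:weights} gives $\mathrm{Var}(X)\leq \mu+\Delta$. If $Z$ is a cycle then $X\leq 1$. By Chebyshev's inequality, it now suffices to find $\cF$ with
\begin{equation}\label{eqn:goal}
\mu\to\infty\qquad\text{and}\qquad\Delta=o(\mu^2).
\end{equation}

Suppose first that the family of all admissible cycles has $\mu\geq L^4$. Fix an admissible $D$. For each neighbour $u\notin D$ of $D$, let $K_u$ be a connected $m$-vertex set in $G-D$ containing $u$, or the whole component of $u$ in $G-D$ if that is small. If $D'$ avoids $K_u$, then the component of $u$ in $G-D-D'$ is either not small or not adjacent to $D'$. Hence every cycle having a small link with $D$ meets $\bigcup_uK_u$, a set of size at most $Lm$. The components of $Z$ are disjoint, so $\Delta\leq Lm\mu=o(\mu^2)$, and (\ref{eqn:goal}) holds.

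We may therefore assume, by Lemma \ref{lem:weights}, that
\begin{equation}\label{eqn:low}
\sum_{D\text{ admissible}}w(D)\leq L^4.
\end{equation}
Let $b(v)$ be the sum of $|D|w(D)$ over the admissible cycles through $v$, so that $\sum_v b(v)\leq L^6$. Put $\eta=N^{-1/2}$, and let $U'$ be the set of those $v\in U$ such that $b(v)\leq\eta$ and all vertices within distance $R$ of $v$ lie in $U$. A vertex of $U$ violating the last condition is within distance $R$ of $S\setminus U$. Thus both $|S\setminus U'|$ and $\partial(U')$ are at most $N^{1/2+o(1)}$.

Let $\cP$ be the set of paths in $G[U']$ of length at most $L/2$, taken with a direction and including those of length zero. A \emph{lens} is an ordered pair $(P,P')$ of paths in $\cP$ with the same first vertex and the same last vertex. Its weight is $w(P)w(P')$, and it is \emph{proper} if $P\neq P'$. The next estimate is of the same kind as the bubble bounds for self-avoiding walks (see \cite{MS}).

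\begin{claim}\label{claim:lens}
The proper lenses starting at a given vertex have total weight at most $25\eta$. For $s\leq L/2$, the proper lenses in which both paths have length at most $s$ have total weight at most $25\sum|D|^2w(D)$, where the sum is over the cycles in $G[U']$ with $|D|\leq 2s$.
\end{claim}

\begin{proof}
The sum of $w(Q)^2$ over the paths $Q$ starting (or ending) at a given vertex is at most $1+\sum_{j\geq1}3\cdot2^{j-1}4^{-j}=5/2$.

Given a proper lens $(P,P')$, let $Q$ be the longest common initial segment, and let $u$ be its last vertex. Both paths continue beyond $u$. Let $v$ be the first vertex of $P$ after $u$ which lies on $P'$. The two segments from $u$ to $v$ form an admissible cycle $D$, and the segments after $v$ form a lens $\Lambda$. The original lens has weight $w(Q)^2w(D)w(\Lambda)$. It is determined by $Q$, $D$, $v$, $\Lambda$ and the choice of the arc of $D$ that belongs to $P$.

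Let $B$ be the maximum over all vertices of the total weight of the lenses starting there. By this decomposition, the proper lenses starting at a given vertex have total weight at most $\frac52\cdot 2\eta\cdot B$. Hence $B\leq \frac52+5\eta B$, so $B\leq 5$ and the first assertion follows. For the second, choose $D$, $u$, $v$ and the arc first, and then sum over $Q$ and $\Lambda$.
\end{proof}

We now show that there is a lot of weight in $U'$. As in the Moore bound (compare \cite{AHL}), the reason is that non-backtracking walks must collide.

\begin{claim}\label{claim:many}
The total weight of the cycles in $G[U']$ of length at most $L/2$ tends to infinity.
\end{claim}

\begin{proof}
Let $s$ be a power of two with $(\log N)^2\leq s\leq L/4$. Sample a walk of length $s$ in $G$ as follows. Choose the first vertex uniformly from $U'$, the first edge uniformly from the three available, and each later edge uniformly from the two that do not backtrack. A given non-backtracking walk of length $j\geq1$ starting in $U'$ is followed with probability $\frac{2}{3|U'|}2^{-j}$. There are $2^{j-1}$ non-backtracking walks of length $j$ ending with a given directed edge, so that edge is used at step $j$ with probability at most $\frac1{3|U'|}$.

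It follows that the walk leaves $U'$ with probability at most $s\,\partial(U')/|U'|=o(1)$. If it stays in $U'$ but repeats a vertex, then some segment of it traces an admissible cycle $D$. Summing over the starting time and over the $2|D|$ rotations and reflections of $D$, we see from (\ref{eqn:low}) that this has probability at most $\sum_D\frac{4s|D|w(D)}{3|U'|}=o(1)$. So the walk belongs to $\cP$ with probability $1-o(1)$. Consequently, for each $1\leq j\leq s$, the paths of length $j$ in $\cP$ have total weight at least $|U'|$.

Let $g(u,v)$ be the total weight of the paths in $\cP$ from $u$ to $v$ with length in $(s/2,s]$. Then $\sum_{u,v}g(u,v)\geq s|U'|/2$, so $\sum_{u,v}g(u,v)^2\geq s^2/4$ by the Cauchy--Schwarz inequality. The last sum is a sum of weights of lenses, and those which are not proper contribute at most $2N2^{-s/2}=o(1)$. By Claim \ref{claim:lens},
\[
\sum_{D\subset G[U'],\ |D|\leq 2s}\frac{|D|^2}{s^2}\,w(D)\geq\frac1{200}.
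\]
Now add these inequalities over all choices of $s$. Each $w(D)$ receives a coefficient of at most $4+1+\frac14+\dots<6$, while the number of choices tends to infinity.
\end{proof}

Call a cycle $D$ \emph{clean} if it is the only cycle in the subgraph induced by the vertices within distance $R$ of $D$.

\begin{claim}\label{claim:clean}
The cycles in $G[U']$ of length at most $L/2$ which are not clean have total weight $o(1)$.
\end{claim}

\begin{proof}
Let $D$ be such a cycle. All vertices within distance $R$ of $D$ lie in $U$. They span an edge which is neither in $D$ nor in a fixed breadth-first forest grown from $V(D)$. Following the forest from the ends of this edge, we find among these vertices either a cycle of length at most $2R+1$, or a path $Q$ of length at most $2R+1$ which has only its two ends in common with $D$.

By (\ref{eqn:low}), $G[U]$ has at most $2^{2R+1}L^4$ cycles of length at most $2R+1$, so only $N^{o(1)}$ vertices are within distance $R$ of such a cycle. Hence the cycles $D$ of the first kind have total weight at most $N^{o(1)}\eta=o(1)$.

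In the second case, $Q$ and the two arcs of $D$ form admissible cycles $D_1,D_2$ with a common vertex in $U'$. They determine $D=D_1+D_2$, and $w(D)=4^{|Q|}w(D_1)w(D_2)$. Choosing $D_1$, the common vertex and $D_2$ in turn, we get a total weight of at most $4^{2R+1}\cdot L^4\cdot L\cdot\eta=o(1)$.
\end{proof}

Let $\cF$ be the family of clean cycles in $G[U']$ of length at most $L/2$. By the last two claims, $\mu\to\infty$. It remains to bound $\Delta$.

For a vertex $v$ of a clean cycle, the third edge at $v$ leads to a complete binary tree. Let $T_v$ consist of the $2^\rho-1\geq m$ vertices of this tree at distance between $1$ and $\rho$ from the cycle. These sets are connected, and they are disjoint for different $v$. In particular, if $D\in\cF$, then $G-D$ has no small component, so it is connected by Claim \ref{claim:giant}. Thus $p(D)=w(D)$.

Fix $D\in\cF$ and let $Y$ be the set of vertices within distance $\rho$ of $D$, so $|Y|\leq L2^\rho\leq L^4$. Given $D'\in\cF$ disjoint from $D$, call $v\in D'$ a \emph{contact} if $T_v$ meets $D$. All contacts lie in $Y$. A small link can only be attached to $D'$ at a contact, and different links are attached at different vertices. So if $D'$ has $q$ contacts, then $\lambda(D,D')-1\leq q$, and $q\geq1$ if there is a small link. The cycles $D'$ with $q=1$ have total weight at most $|Y|\eta$.

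Suppose that $q\geq2$. An arc of $D'$ between two contacts extends by at most $2\rho$ edges to a path which has only its two ends in common with $D$. As $D$ is clean, this path is longer than $2R$. So the contacts divide $D'$ into $q$ paths of length at least $2R-2\rho\geq R$. Let $h(u,v)$ be the total weight of the paths in $\cP$ from $u$ to $v$ of length at least $R$. By Claim \ref{claim:lens}, $h(u,v)^2\leq 3\cdot2^{-R}+25\eta\leq L^{-10}$. Hence the cycles $D'$ with $q$ contacts have total weight at most $(|Y|L^{-5})^q\leq L^{-q}$. By Lemma \ref{lem:weights},
\[
\Delta\leq\sum_{D\in\cF}p(D)\Big(2L^4\eta+\sum_{q\geq2}(2/L)^q\Big)=o(\mu).
\]
This proves (\ref{eqn:goal}) and hence the lemma.
\end{proof}

From now on, let $C$ be a positive integer given by Lemma \ref{lem:thin} for $\epsilon=1/4$, and put $\ell=35C^3$ and $\gamma=2^{-\ell-3}$. For the rest of this subsection, we assume that $r$ is sufficiently large and that $G$ has at least $(1/2-\gamma)2^r$ cycles.

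For a cycle $D$, let $A(D)$ be the space of linear functionals $\cC(G)\to\mathbb{F}_2$ that vanish on $\cC(G-D)$. Then $E_D$ holds if and only if $\phi(Z)=\phi(D)$ for all $\phi\in A(D)$, and therefore $|A(D)|=1/p(D)\leq2^{|D|}$. For disjoint cycles we likewise have $|A(D)+A(D')|=1/\PP(E_D\cap E_{D'})$, so Lemma \ref{lem:weights} gives
\begin{equation}\label{eqn:int}
|A(D)\cap A(D')|=2^{\lambda(D,D')-1}.
\end{equation}

\begin{lemma}\label{lem:parity}
There are $k\geq10$ disjoint cycles $D_1,\dots,D_k$ of length at most $C$ and a non-zero functional $\phi$ such that $\bigcap_iA(D_i)=\{0,\phi\}$. Furthermore, $\phi\in A(D)$ for every cycle $D$ of length at most $\ell$.
\end{lemma}

\begin{proof}
Let $k\geq 10$ be a constant which is large in terms of $C$ and $\ell$. Since $r$ is large, the complement of any bounded set of vertices is thin. So by Lemma \ref{lem:thin} we can greedily find any prescribed constant number of disjoint cycles of length at most $C$. The corresponding sets $A(D)$ have size at most $2^C$. By the sunflower lemma of Erd\H os and Rado \cite{ER}, any sufficiently long list of sets of bounded size has $k$ members whose pairwise intersections are all equal. This gives disjoint cycles $D_1,\dots,D_k$ of length at most $C$ and a space $K$ with $A(D_i)\cap A(D_j)=K$ for all $i\neq j$.

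We claim that $|K|\leq2$. Otherwise $\lambda(D_1,D_2)\geq3$ by (\ref{eqn:int}), so two links $\Lambda,\Lambda'$ between $D_1$ and $D_2$ avoid $D_3$. Let $\chi(Z)$ be the parity of the number of edges of $Z$ joining $D_1$ to $\Lambda$; if $\Lambda$ is an edge, we count that edge itself. This equals the corresponding parity for $D_2$, so $\chi\in A(D_1)\cap A(D_2)\subset A(D_3)$. However, there is a cycle $Q$ which goes from $D_1$ to $D_2$ through $\Lambda$ and returns through $\Lambda'$. It avoids $D_3$ and has $\chi(Q)=1$, a contradiction.

Let $E$ be the event that every functional in $K$ vanishes on $Z$, so $\PP(E)=1/|K|$. These functionals vanish on each $D_i$, because $D_i$ avoids the other cycles, and so $E_{D_i}\subset E$. By Lemma \ref{lem:weights} and (\ref{eqn:int}), the events $E_{D_i}$ are pairwise independent conditional on $E$. Each has conditional probability at least $2^{-C}$, and at most one of them holds if $Z$ is a cycle. As $k$ is large, Chebyshev's inequality gives
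\begin{equation}\label{eqn:even}
\PP(Z\text{ is a cycle}\mid E)\leq 2^{-\ell-2}.
\end{equation}
In particular $K\neq\{0\}$, so $K=\{0,\phi\}$ for some $\phi\neq0$. Since $Z$ is a cycle with probability at least $1/2-\gamma$, it follows from (\ref{eqn:even}) that
\[
\PP(Z\text{ is not a cycle}\mid\phi(Z)=1)\leq2^{-\ell-2}+2\gamma=2^{-\ell-1}.
\]
Now suppose that $|D|\leq\ell$ and $\phi\notin A(D)$. Then $E_D$ is independent of $\phi(Z)$. When $E_D$ holds, $Z$ is a cycle only if $Z=D$. So the conditional probability above is at least $2^{-\ell}-2^{1-r}$, which is a contradiction for large $r$.
\end{proof}

Note that (\ref{eqn:even}) bounds the proportion of cycles by $1/2+2^{-\ell-3}$. As the argument works with any larger constant in place of $\ell$, this already gives the conjectured asymptotics for loopless cubic graphs. We continue towards the exact structure.

\begin{lemma}\label{lem:ring}
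There is a partition $V(G)=V_1\cup\dots\cup V_t$ with $t\geq10$ such that, with indices taken modulo $t$,
\begin{itemize}
\item each $G[V_i]$ is connected and has at most $5C^3$ vertices,
\item for $i\neq j$, there is an edge between $V_i$ and $V_j$ if and only if $j=i\pm1$,
\item a cycle which uses an odd number of the edges between some $V_{i-1}$ and $V_i$ meets every cycle of length at most $\ell$.
\end{itemize}
\end{lemma}

\begin{proof}
Extend the cycles given by Lemma \ref{lem:parity} to a maximal family $D_1,\dots,D_t$ of disjoint cycles of length at most $C$. Let $H$ be obtained from $G$ by contracting each $D_i$ to a vertex $v_i$, keeping all edges not in these cycles. The natural map $\cC(G)\to\cC(H)$ is onto, and its kernel is spanned by the $D_i$. We have $\phi\in A(D_i)$ for all $i$. Hence $\phi$ vanishes on this kernel and defines a non-zero functional on $\cC(H)$, which vanishes on every element avoiding some $v_i$.

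Take a cycle $Q$ in $H$ with $\phi(Q)=1$. It passes through every $v_i$, and we relabel so that they appear in the order $v_1,\dots,v_t$. Suppose that a path in $H$ joins two non-consecutive vertices $v_i,v_j$ and contains no other contracted vertex. Adding it modulo $2$ to each of the two arcs of $Q$ between $v_i$ and $v_j$, we get two elements of $\cC(H)$ with sum $Q$. Each of them avoids some contracted vertex, so $\phi(Q)=0$, a contradiction.

Thus edges between different $D_i$ only join consecutive ones, and each component $T$ of $G-\bigcup_iD_i$ is adjacent to just one of the cycles or to two consecutive ones. In particular $\partial(T)\leq2C$. By maximality and Lemma \ref{lem:thin}, $T$ is not thin, so $|T|<4C^2$. Let $V_i$ consist of $D_i$ and the components that are adjacent only to $D_i$, or to both $D_i$ and $D_{i+1}$. There are at most $C$ such components, so the first two properties hold.

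Let $\chi(Z)$ be the parity of the number of edges of $Z$ between $V_{i-1}$ and $V_i$. This does not depend on $i$, and all these edges have an end in $D_i$, so $\chi\in\bigcap_iA(D_i)$. The cycle $Q$ uses exactly one of these edges, so $\chi\neq0$. Hence $\chi=\phi$, and the third property follows from Lemma \ref{lem:parity}.
\end{proof}

It is convenient to unroll $G$. Let $\tG$ be the infinite cubic graph with \emph{layers} $\widetilde V_i$ for $i\in\mathbb{Z}$, in which $\widetilde V_i$ induces a copy of $G[V_i]$ and is joined to $\widetilde V_{i+1}$ just as $V_i$ is joined to $V_{i+1}$. Then $G$ is the quotient of $\tG$ by the shift by $t$ layers. A \emph{line} is a two-way infinite path along which the index of the layer tends to $-\infty$ in one direction and to $+\infty$ in the other. We traverse lines from left to right.

\begin{lemma}\label{lem:lines}
Every cycle of $\tG$ meets every line.
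\end{lemma}

\begin{proof}
First let $D$ be a cycle lying in seven consecutive layers, say $\widetilde V_1,\dots,\widetilde V_7$, so $|D|\leq\ell$. A line avoiding $D$ contains a path from $\widetilde V_0$ to $\widetilde V_8$ whose inner vertices lie in these seven layers. Project this path to $G$ and close it up inside $V_8\cup\dots\cup V_t$. The resulting cycle uses exactly one edge between $V_0$ and $V_1$ and avoids the projection of $D$, contradicting Lemma \ref{lem:ring}.

Next we show that there are no three disjoint paths from $\widetilde V_0$ to $\widetilde V_5$; the same argument applies to $\widetilde V_i$ and $\widetilde V_{i+5}$. If there are, we may assume that their inner vertices lie in $\widetilde V_1,\dots,\widetilde V_4$. Each of these four layers is connected and meets all three paths, so it contains a path which joins two of them and is otherwise disjoint from all three. Two of the four connections join the same pair. This gives a cycle inside these four layers which avoids the third path. The third path extends to a line avoiding this cycle, contrary to the previous paragraph.

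Finally, a cycle meeting at least eight layers, say both $\widetilde V_{-1}$ and $\widetilde V_6$, contains two disjoint paths from $\widetilde V_0$ to $\widetilde V_5$. A line avoiding it would provide a third.
\end{proof}

We are ready to prove the stability theorem.

\stabthm*

\begin{proof}
Take $\gamma$ and $\tG$ as above. A bridge of $\tG$ cannot cut off a finite part, as that part would contain a cycle which no line meets. So every bridge separates the far left from the far right, and lies on every line. No vertex is incident with two bridges, since its third edge would also be a bridge and no line uses all three.

Call a pair of lines a \emph{frame} if their only common edges are the bridges. As $\tG$ is cubic, their only common vertices are then the ends of the bridges, and all edges at these vertices belong to the frame. We check that a frame exists. If $\tG$ has a bridge, then by periodicity it is a chain of finite $2$-edge-connected graphs joined by bridges, and we apply Menger's theorem in each of them. Otherwise, Menger's theorem and compactness give an integer flow of value two from left to right with at most one unit on each edge. Its support is $2$-regular, and at least two of its components are lines.

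\begin{claim}\label{claim:frame}
Every frame $(P,P')$ covers all vertices of $\tG$, and every edge outside it joins $P\setminus P'$ to $P'\setminus P$.
\end{claim}

\begin{proof}
Suppose that a path has only its ends in common with the frame, and that both ends lie on $P$. With a segment of $P$ it forms a cycle. This cycle uses no bridge, so it contains no end of a bridge, and hence it avoids $P'$. This contradicts Lemma \ref{lem:lines}, and the same holds with $P$ and $P'$ interchanged.

It remains to exclude a component $T$ of $\tG-P-P'$. By the above, $T$ sends at most one edge to each line, and by Lemma \ref{lem:lines} it is a tree. A finite tree would send at least three edges to the frame. An infinite tree in which all but at most two vertices have degree three grows exponentially, whereas balls in $\tG$ grow linearly.
\end{proof}

Fix a frame $(P,P')$ and call the edges outside it \emph{transverse}. They form a perfect matching between $P\setminus P'$ and $P'\setminus P$. Say that transverse edges $ab'$ and $a'b$ \emph{cross} if $a$ precedes $a'$ on $P$ and $b$ precedes $b'$ on $P'$. In this case no bridge separates any two of the four vertices, and we obtain a new frame as follows. One line follows $P$ up to $a$ and $P'$ from $b'$ onwards, and the other follows $P'$ up to $b$ and $P$ from $a'$ onwards. By Claim \ref{claim:frame} the new frame also covers all vertices, so $aa'$ and $bb'$ are edges of $P$ and $P'$. Thus $aa'bb'$ is a square with left half-edges at $a$ and $b$.

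If a transverse edge crossed two others, then those two would cross each other, although their ends are not consecutive on $P$. So the crossing pairs are disjoint. Hence the crossing pairs, the uncrossed transverse edges and the bridges partition the vertices into squares, rungs and bars, which $P$ and $P'$ visit in the same order. In other words, $\tG$ is an infinite chain of beads.

This decomposition does not depend on the frame. Indeed, a minimal set of two edges separating the far left from the far right contains one edge of each line, and no transverse edge joins its two sides, so it is a junction. Conversely, every junction is such a set. Therefore the shift preserves the decomposition, and $G$ is a necklace.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

It remains to compare the necklaces with each other and to remove the assumption that the graph is cubic.

\begin{lemma}\label{lem:count}
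Every necklace with cyclomatic number $r$ has more than $2^{r-1}$ cycles. For large $r$, the graph $N_r$ has more cycles than any other such necklace, and their number is given by the formula in Theorem \ref{thm:main}.
\end{lemma}

\begin{proof}
Consider a necklace with $x$ squares, $y$ rungs and $z$ bars, so $r-1=2x+y+z$. An element of its cycle space uses the same number of edges modulo $2$ from every junction. Call it odd or even accordingly. There are $2^{r-1}$ odd elements. Each of them crosses every bead along a path, which leaves no room for another component, so all of them are cycles. Let $M$ be the number of even cycles.

There are $x$ even cycles which use no junction. Every other one uses both edges of each junction that it meets. If $z=0$, it may run twice around the whole necklace; there are $2^{x-1}$ such cycles if $x\geq1$, and at most one if $x=0$. Otherwise, it runs back and forth along an interval of at least two beads and turns in the first and the last. A bar can only be at an end of such an interval, and a single bar may serve as both ends. There are two possibilities in each square of the interval and one in each other bead. So an interval containing $j$ squares carries exactly $2^j$ cycles. In particular, $M>0$.

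For $N_r$ with $r$ odd, this gives
\[
M=x+2^{x-1}+x\sum_{j=2}^x2^j=(4x+1)2^{x-1}-3x.
\]
For $r$ even, counting the intervals without and with the rung separately, we get
\[
M=x+2^{x-1}+\sum_{j=2}^x(x-j+1)2^j+\sum_{j=1}^x(j+1)2^j=(4x+9)2^{x-1}-3x-4.
\]
In both cases $M=(r+O(1))2^{x_0}$, where $x_0=\lfloor(r-1)/2\rfloor$.

Suppose that $z\geq1$, and cut the necklace open at a bar, leaving a copy of that bar at both ends. For each $i$, at most $y+z+1$ beads have exactly $i$ squares before them, and similarly after them. Summing over the first and the last bead of an interval gives $M\leq x+4(y+z+1)^22^x$. Since $y+z\leq2(x_0-x)+1$, this is $O(2^{x_0})$.

Now let $z=0$. If $x=0$, then $M\leq r^2$. Otherwise, let $y_1,\dots,y_x$ be the numbers of rungs between consecutive squares. An interval is determined by the junction before it and the junction after it. So for $0\leq j\leq x$, the number of intervals which omit exactly $j$ squares is at most
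\[
\sum_{i=1}^x(y_i+1)(y_{i+j}+1)\leq\sum_{i=1}^x(y_i+1)^2\leq x+2y+y^2,
\]
with indices taken modulo $x$. Hence $M\leq x+2^{x-1}+2^{x+1}(x+2y+y^2)$. If $x<x_0$, then using $2x\leq r$ and $y\leq2(x_0-x)+1$, this is at most $(r/2+O(1))2^{x_0}$. The only remaining necklace has $z=0$ and $x=x_0$, and it is $N_r$.
\end{proof}

\mainthm*

\begin{proof}
Let $G$ be a connected graph with cyclomatic number $r$ and $\psi(r)$ cycles. By Lemma~\ref{lem:count}, $\psi(r)>2^{r-1}$. Deleting vertices of degree one and suppressing vertices of degree two changes neither $r$ nor the number of cycles, so we may assume that all degrees are at least three. We must show that $G=N_r$.

Following Entringer and Slater \cite{ES}, replace any vertex of degree at least four by two adjacent vertices, dividing its half-edges so that both have degree at least three. This preserves $r$. Distinct cycles of the old graph lift to distinct cycles of the new one, and the new edge is not a chord of any of these lifts. Repeating the operation, we arrive at a cubic graph $G^*$ which also has $\psi(r)$ cycles.

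If $G^*$ had a bridge, then its two sides would have cyclomatic numbers $r_1,r_2\geq1$ with $r_1+r_2=r$, and there would be at most $2^{r_1}+2^{r_2}-2\leq2^{r-1}$ cycles. So $G^*$ has no bridge, and hence no loop. By Theorem \ref{thm:stab} and Lemma \ref{lem:count}, $G^*=N_r$, which gives the value of $\psi(r)$.

Finally, every edge of $N_r$ is a chord of some Hamilton cycle. For an edge inside a bead, take a suitable cycle running twice around the necklace. For an edge of a junction, take an odd Hamilton cycle through the other edge of that junction. So if any vertex had been split, then the last splitting would have strictly increased the number of cycles. Hence $G=G^*=N_r$.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

Some lower bound on $r$ is needed in Theorem \ref{thm:main}. The Petersen graph has cyclomatic number $6$ and contains $57$ cycles, while $N_6$ contains $56$. The value of $r_0$ given by our proof is very large, and we have made no attempt to optimise it.

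Since $N_r$ is simple and Hamiltonian, Theorem \ref{thm:main} also solves the problem studied in \cite{RS,Shi} for large $k$: the maximum number of cycles in a graph consisting of a Hamilton cycle and $k$ chords is $\psi(k+1)$.

Theorem \ref{thm:stab} also makes the planar result of Aldred and Thomassen \cite{AT} exact.

\begin{proposition}
For large $r$, the maximum number of cycles in a connected planar graph with cyclomatic number $r$ is $2^{r-1}+(r-1)(r-2)$, and it is attained by the prism over $C_{r-1}$.
\end{proposition}

\begin{proof}
The prism is a necklace of $r-1$ rungs, and it has this many cycles by the count in Lemma \ref{lem:count}. Vertices can be split so as to preserve planarity. So, as in the proof of Theorem~\ref{thm:main}, the maximum is attained by a planar necklace. It contains no square, since contracting the preceding bead to one vertex and all the remaining beads outside the square to another would give a $K_{3,3}$ minor. If it contains a bar, then it has at most $\binom r2<(r-1)(r-2)$ even cycles. Otherwise it is the prism or the M\"obius ladder, and the latter is not planar.
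\end{proof}

The whole vertex set is thin, and splitting vertices does not decrease the girth. Hence Lemma \ref{lem:thin} has the following consequence.

\begin{proposition}
For every $\epsilon>0$ there exists $g$ such that every connected graph with minimum degree at least three, girth at least $g$ and cyclomatic number $r$ has fewer than $\epsilon2^r$ cycles.
\end{proposition}

It would be interesting to find the correct dependence of $\epsilon$ on $g$.

\end{document}
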